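\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Pf{\mathrm{Pf}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\GL{\mathrm{GL}}
\newcommand\D{\mathrm{D^b}}
\newcommand\RG{\mathrm R\Gamma}
\newcommand\Lo{\otimes^{\mathrm L}}
\newcommand\op{\mathrm{op}}
\newcommand\fm{\mathfrak m}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}\newcommand\cH{\mathcal H}\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}\newcommand\cN{\mathcal N}\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}\newcommand\cQ{\mathcal Q}\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}\newcommand\cW{\mathcal W}
\newcommand\sA{\mathsf A}\newcommand\sB{\mathsf B}\newcommand\sC{\mathsf C}
\DeclareMathOperator\Hom{Hom}
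\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\Rep{Rep}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Pfaffian-Grassmannian equivalence over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Pfaffian-Grassmannian derived equivalence holds over every commutative ring, and so in every characteristic. More generally, we establish homological projective duality over $\Z$ for non-commutative resolutions of Pfaffian varieties of every size and rank. The central step is a Koszul duality between two algebras of covariants for symplectic groups, built from tilting modules and a spin representation.
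\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dual linear sections of the Grassmannian $\Gr(2,7)$ and of the Pfaffian variety in $\P^{20}$ give two Calabi--Yau three-folds which are derived equivalent without being birational. R\o dland \cite{Rod} noticed that they seem to share a mirror, and Hori and Tong \cite{HT} explained this using a non-abelian gauge theory. The derived equivalence was proved by Borisov--C\u{a}ld\u{a}raru \cite{BC}, by Kuznetsov \cite{KuzLines}, and again, along the lines of the gauge theory, by Addington--Donovan--Segal \cite{ADS}.

Kuznetsov conjectured that this is one instance of a homological projective duality between non-commutative resolutions of Pfaffian varieties of all sizes and ranks. Rennemo and Segal \cite{RS} proved his conjecture for matrices of odd size. For even size the literature contains partial results \cite{ST, RS, RSadd, Pir} and a numerical prediction \cite{Han}.

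All of this work is in characteristic zero. The varieties, however, are defined over $\Z$. So is the general theory of homological projective duality, by work of Perry, who expects many of the known examples to extend to general bases \cite[\S1.3]{Per}. Spreading out a complex equivalence gives no information at any given prime, and the existing proofs meet two obstacles:
\begin{itemize}
\item Taking invariants is not exact. For example, in characteristic 2 the sequence $0\to\wedge^2S\to S\otimes S\to\Sym^2S\to0$ does not split, so the bundles generating the window of \cite{ADS} have higher Ext groups on the ambient stack.
\item Bott's theorem fails, and with it the calculations on Grassmannians and the local cohomology calculations which show that the windows have the right size.
\end{itemize}
In this paper we prove the duality over $\Z$, for all sizes and ranks. No prime is inverted and the linear sections are arbitrary. The proof does not use the known cases of the duality.

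\subsection{Calabi--Yau three-folds}

Let $k$ be a commutative ring, let $V=k^7$, and let $L\subset\wedge^2V^\vee$ be a direct summand of rank 7, with annihilator $L^\perp\subset\wedge^2V$. Writing $\Pf$ for the scheme of 2-forms of rank at most 4, we set
\[ Y_1=\Gr(2,V)\cap\P L^\perp,\qquad Y_2=\Pf\cap\P L. \]

\begin{thm}\label{thm:CY}
If $Y_1$ is smooth of relative dimension $3$ over $k$ then so is $Y_2$, and there is a $k$-linear equivalence
\[ \Perf(Y_1)\simeq\Perf(Y_2). \]
More generally, this equivalence holds whenever $\P L$ is disjoint from the locus of forms of rank $2$, provided the intersections are taken in the derived sense.
\end{thm}

For $k=\mathbb C$ the first statement is the main theorem of \cite{ADS}. By Bertini's theorem its hypothesis holds for generic $L$ over any algebraically closed field.

\subsection{Pfaffians of any size and rank}

Fix integers $s,q\geq1$ and $\epsilon\in\{0,1\}$, and put
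\[ v=2s+2q+1-\epsilon,\qquad V=\Z^v,\qquad U=\wedge^2V. \]
Let $\Pf_s\subset\P U$ and $\Pf_q\subset\P U^\vee$ be the loci of rank at most $2s$ and $2q$. These are projectively dual. In \S\ref{sect:sheaves} we construct coherent sheaves of algebras $\cA$ on $\Pf_s$ and $\cB$ on $\Pf_q$, flat over $\Z$, with idempotent sections $e$ and $f$ respectively.

Let $T$ be a quasi-compact separated scheme and $L\subset U^\vee\otimes\cO_T$ a subbundle of rank $c$. Let $c'=\binom v2-c$ be the rank of $L^\perp$. We write $\cA_L$ and $\cB_L$ for the derived pullbacks of $\cA$ and $\cB$ to $\P L^\perp$ and $\P L$, and $\D$ for the derived category of right dg modules with bounded coherent cohomology.

For $0\le j<sv$, let $\sA_j\subset\Perf(\cA_L)$ be the thick $T$-linear subcategory generated by $\cA_L$ if $j<sv-\epsilon v/2$, and by $e\cA_L$ otherwise. For $0\le j<qv$ define $\sB_j$ in the same way, using $q$, $\cB_L$ and $f$.

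\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}
\item The algebras $\cA$ and $\cB$ are non-commutative resolutions. That is, over any regular noetherian ring all their coherent modules are perfect, and on the loci of rank exactly $2s$ and $2q$ they are endomorphism algebras of vector bundles.
\item If $T$ is regular and noetherian, there are $T$-linear semi-orthogonal decompositions
\begin{align*}
\D(\cA_L)&=\big\langle \sA_{sv-1}(c+1-sv),\,\ldots,\,\sA_{c+1}(-1),\,\sA_c,\ \sC\big\rangle,\\
\D(\cB_L)&=\big\langle \sC',\ \sB_{c'},\,\sB_{c'+1}(1),\,\ldots,\,\sB_{qv-1}(qv-1-c')\big\rangle,
\end{align*}
and a $T$-linear equivalence $\sC\simeq\sC'$. Each $\sA_j$ or $\sB_j$ which appears is the category of perfect modules on $T$ over a finite $\Z$-algebra that does not depend on $L$.
\item For arbitrary $T$ the same holds with $\Perf$ in place of $\D$.
\end{enumerate}
\end{thm}

There are no components $\sA_j$ if $c\geq sv$, and no components $\sB_j$ if $c'\geq qv$. The cases $c=0$ and $c'=0$ give Lefschetz decompositions of the two resolutions. Taking $T=\P U$ and $L^\perp=\cO(-1)$ identifies $\D(\cA)$, linearly over $\P U$, with the interesting component of the universal hyperplane section of $(\Pf_q,\cB)$. This is the definition of homological projective duality \cite{KuzHPD,Per}, so we obtain:

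\begin{cor}
$(\Pf_s,\cA)$ is homologically projectively dual to $(\Pf_q,\cB)$ over $\Z$, and hence over every base.
\end{cor}

\subsection{Outline of proof}

The sheaves $\cA_L$ and $\cB_L$ come from graded dg algebras $E$ and $F$, introduced in Section~\ref{sect:cats}. We pass from one side to the other through categories of graded modules:
\[ \D(\cA_L)\ \xrightarrow{\ \Psi_1\ }\ \cW(E)\ \supset\ \cH(E)\ \xleftarrow{\ \Phi\ }\ \cH(F)^\op\ \subset\ \cW(F)^\op\ \xleftarrow{\ \Psi_2\ }\ \D(\cB_L). \]
(We are suppressing a parity condition on the modules.) There are three steps.
\begin{itemize}
\item In Section~\ref{sect:koszul} we show that $E$ and $F$ are Koszul dual. This gives a contravariant equivalence $\Phi$ which exchanges free modules with modules concentrated in a single degree.
\item In Section~\ref{sect:windows} we decompose a window $\cW(E)$ into free modules and a remainder $\cH(E)$. The remainder is defined by two conditions, and $\Phi$ exchanges them.
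\item In Section~\ref{sect:pfaffian} we identify the windows with categories of sheaves, using Serre's theorem. This gives $\Psi_1$ and $\Psi_2$.
\end{itemize}
The first two steps rest on a single bound on weights, Lemma~\ref{lem:weights}, which takes the place of Bott's theorem.

\begin{rem}
The closest earlier work is \cite{RS}. Over $\mathbb C$ our algebras are Morita equivalent to the resolutions of \v{S}penko--Van den Bergh \cite{SV} used there, and for odd $v$ Theorem~\ref{thm:koszul} is a form of the equivalence by which Rennemo and Segal interpret Hori's duality \cite{Hori}. The plan of deducing projective duality from an affine duality and a window theorem is theirs, as is the use of the quadratic form on $\Hom(S,Q)$ to construct a kernel. Complex versions of Proposition~\ref{prop:window} appear in \cite{RS,RSadd}. They prove the affine duality over the smooth locus and extend it by a Cohen--Macaulay argument. We instead prove directly that one explicit complex is exact (Proposition~\ref{prop:exact}), by an argument which is insensitive both to the characteristic and to the parity of $v$.
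\end{rem}

\begin{rem}
Replacing irreducible representations by tilting modules follows the work of Buchweitz--Leuschke--Van den Bergh \cite{BLV} and Efimov \cite{Efi} on Grassmannians. Lemma~\ref{lem:howe} is due to Adamovich and Rybnikov \cite{AR}. Our handling of graded modules is modelled on \cite{BGS} and on Orlov's theorem \cite{Orl}. The complexes in Lemma~\ref{lem:weights} are of the type studied in \cite{Wey,DS,SV}.
\end{rem}

\section{Categories of representations and modules}\label{sect:cats}

\subsection{Good filtrations}

Let $G=\Sp(S)$ be a symplectic group over an algebraically closed field, with Weyl modules $\Delta(\gamma)$ and dual Weyl modules $\nabla(\gamma)$. A representation is \emph{good} if it is filtered by dual Weyl modules, and \emph{tilting} if both it and its dual are good. We say that it has \emph{width at most $m$} if every coordinate of every weight lies in $[-m,m]$. The finite-dimensional representations of width at most $m$ form a category $\Rep_m(G)$. We use the following standard facts; see \cite[II.4, II.A, II.E]{Jan} and \cite{Rin}.
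\begin{enumerate}
\item[(G1)] Tensor products of good modules are good. The modules $\Sym^iS$ are good, and the modules $\wedge^iS$ are tilting \cite{Don,AR}.
\item[(G2)] A good module has no higher cohomology, and the dimension of its space of invariants depends only on its character. The total cohomology of any finite-dimensional module is finite-dimensional.
\item[(G3)] $\Rep_m(G)$ is the category of modules over a quasi-hereditary algebra $\mathrm S_m(G)$, and its Ext groups agree with those of $G$. This algebra has finite global dimension, and its dimension is $\sum_{\gamma_1\le m}(\dim\nabla(\gamma))^2$. The largest submodule of width at most $m$ in a good module is good.
\item[(G4)] Let $\Xi\in\Rep_m(G)$ be a \emph{full} tilting module, meaning that it contains every indecomposable tilting module of width at most $m$ as a summand. Then $\RHom(\Xi,-)$ is an equivalence from $\D(\Rep_mG)$ to the bounded derived category of right $\End(\Xi)$-modules. Every good module in $\Rep_m(G)$ has a finite left resolution by summands of sums of copies of $\Xi$. A module $M\in\Rep_m(G)$ has a good dual if and only if $\Ext^{>0}(M,\Xi)=0$.
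\end{enumerate}

Suppose a representation is finite and free over $\Z$, and has good geometric fibres. By (G2) and universal coefficients \cite[I.4.18]{Jan}, its invariants are free and commute with any base change. All our algebras and bimodules will be made of such pieces. So to check that a map between them is a quasi-isomorphism, or that some perfect modules generate, it suffices to work over algebraically closed fields. Duals of graded modules are always taken degree by degree.

\subsection{Two algebras of covariants}

Let $S$ and $Q$ be symplectic $\Z$-modules of ranks $2s$ and $2q$, and set
\[ G_1=\Sp(S),\quad X_1=\Hom(S,V),\qquad G_2=\Sp(Q),\quad X_2=\Hom(V,Q). \]
Pushing forward the Poisson bivector of $S$, and pulling back the form on $Q$, gives invariant quadratic maps
\[ \mu_1\colon X_1\to U,\qquad \mu_2\colon X_2\to U^\vee. \]
For a symplectic basis $a_i,b_i$ of $S$, the formula $\mathfrak q(z)=\sum_i\omega_Q(za_i,zb_i)$ defines a split non-degenerate quadratic form on $\Hom(S,Q)$, and
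\begin{equation}\label{eq:W} \mathfrak q(yx)=\langle\mu_1(x),\mu_2(y)\rangle. \end{equation}
Let $\Sigma=\Sigma^0\oplus\Sigma^1$ be its spin module, with Clifford multiplication $\mathrm{cl}(z)$ satisfying $\mathrm{cl}(z)^2=\mathfrak q(z)$. Since $G_1\times G_2$ is simply connected it acts on $\Sigma$, and $\Sigma$ is self-dual.

A Lagrangian splitting of $Q$ gives an isomorphism of $G_1$-modules
\[ \Sigma\cong(\wedge^\bullet S)^{\otimes q}=\bigoplus\wedge^{i_1}S\otimes\cdots\otimes\wedge^{i_q}S, \]
in which the displayed summand has $G_2$-weight $(s-i_1,\ldots,s-i_q)$. Let $e$ be the projection onto the summands with $i_q=0$. Every dominant weight of width at most $q$ is the highest weight of one of the summands. So on geometric fibres $\Sigma$ is a full tilting module in $\Rep_q(G_1)$, and $e\Sigma$ is a full tilting module in $\Rep_{q-1}(G_1)$. Symmetrically, $\Sigma\cong(\wedge^\bullet Q)^{\otimes s}$ is full tilting in $\Rep_s(G_2)$, and there is a $G_2$-equivariant idempotent $f$ with $f\Sigma$ full tilting in $\Rep_{s-1}(G_2)$.

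Our two algebras are
\[ A=\big(\End\Sigma\otimes\cO(X_1)\big)^{G_1},\qquad B=\big(\End\Sigma\otimes\cO(X_2)\big)^{G_2}, \]
graded by polynomial degree. Via $\mu_1$ and $\mu_2$ they are algebras over $R_1=\Sym U^\vee$ and $R_2=\Sym U$, whose generators we put in degree 2. By (G1) their formation commutes with base change.

The symplectic form induces a perfect pairing on each $\wedge^{i_1}S\otimes\cdots\otimes\wedge^{i_q}S$. Taking adjoints gives a graded $R_1$-linear anti-automorphism $\tau$ of $A$ which fixes $e$, and similarly for $B$. So we may exchange left and right modules, and the whole situation is symmetric in $(S,V)$ and $(Q,V^\vee)$.

\subsection{Howe duality}

We first analyse the degree zero parts $A_0=\End_{G_1}\Sigma$ and $B_0=\End_{G_2}\Sigma$.

\begin{lem}[\cite{AR}]\label{lem:howe}
Over an algebraically closed field, the natural maps $\mathrm S_s(G_2)\to A_0$ and $\mathrm S_q(G_1)\to B_0$ are isomorphisms.
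\end{lem}
\begin{proof}
We include a short deduction from Howe's theorem \cite[\S3.8]{Howe}. That theorem says that in characteristic zero $\Sigma=\bigoplus\nabla(\gamma)\boxtimes\nabla(\gamma^\dagger)$, where $\gamma\mapsto\gamma^\dagger$ is a bijection between the dominant weights in $\Rep_q(G_1)$ and those in $\Rep_s(G_2)$, with $0^\dagger=(s,\ldots,s)$. By (G2) and (G3), $\mathrm S_s(G_2)$ and $A_0$ therefore have the same dimension in every characteristic. It remains to show that $G_2$ spans $A_0$.

Let $\bar Q$ be $Q$ with the opposite form. Then $\End\Sigma$ is the spin module for the pair $(S,Q\oplus\bar Q)$. In particular it is a tilting module for $\Sp(Q\oplus\bar Q)$, whose highest weight $\lambda=(s,\ldots,s)$ has multiplicity one. The identity is the pure spinor attached to the diagonal Lagrangian in $Q\oplus\bar Q$, so it is a highest weight vector and generates a copy of $\Delta(\lambda)$ inside $A_0=(\End\Sigma)^{G_1}$. By Howe's theorem for this new pair, and (G2), the inclusion $\Delta(\lambda)\subset A_0$ is an equality. Finally the orbit of the diagonal under $G_2\times1$ is dense in the Lagrangian Grassmannian, so $\Delta(\lambda)$ is spanned by the $G_2$-translates of the identity.
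\end{proof}

So over such a field we can identify right $A_0$-modules with $\Rep_s(G_2)$, using inversion in $G_2$. We let $G_2$ act on each $A_d$ by left multiplication.

\begin{lem}\label{lem:good}
Over an algebraically closed field, $A_d^\vee$ is a good $G_2$-module of width at most $s$.
\end{lem}
\begin{proof}
By self-duality of $\Sigma$ we have $A_d\cong\Hom_{G_1}(\Sigma,N)$, where $N=\Sigma^\vee\otimes\cO(X_1)_d$ is a good $G_1$-module and $G_2$ acts on the first argument. By (G3) we may replace $N$ by its largest submodule of width at most $q$. The equivalence $\RHom_{G_1}(\Sigma,-)$ of (G4) sends $N$ to $A_d$, and sends the injective object $\mathrm S_q(G_1)^\vee$ to $\Sigma^\vee\cong\Sigma$. Hence $\Ext_{G_2}^{>0}(A_d,\Sigma)=0$, and we apply (G4) to $G_2$.
\end{proof}

Over $\Z$ we define a $(B_0,A_0)$-bimodule
\[ \Theta=\Hom_{G_2}(\Sigma,A_0^\vee)^\vee. \]
By Lemma~\ref{lem:howe} its geometric fibres are just $\Sigma$, with $G_2$ acting on the right by inversion.

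\begin{lem}\label{lem:degzero}
The following hold over $\Z$, and hence over any ring.
\begin{enumerate}
\item The algebras $A_0$, $B_0$, $eA_0e$ and $fB_0f$ are smooth and proper.
\item The functor $\phi=\RHom_{B_0}(-,\Theta)$ is an anti-equivalence from perfect left $B_0$-modules to perfect right $A_0$-modules. In particular $\Theta$ generates the latter category.
\item The modules $eA_0$ and $f\Theta$ together also generate that category.
\end{enumerate}
\end{lem}
\begin{proof}
The four algebras are finite and free over $\Z$, and $eA_0e$ is the algebra $A_0$ for the pair $(s,q-1)$. Their geometric fibres have finite global dimension by Lemma~\ref{lem:howe} and (G3), which gives (1). Part (2) can be checked on fibres, where it follows from (G4).

For (3) we again pass to a fibre, and show that every $\Delta(\delta)$ in $\Rep_s(G_2)$ is generated. If $\delta_1<s$ then $\Delta(\delta)$ is generated by $f\Sigma$. If $\delta_1=s$ then the simple module of highest weight $\delta$ has weights with last coordinate $\pm s$, so it is not killed by $e$. Its projective cover is therefore a summand of $eA_0$. This cover surjects onto $\Delta(\delta)$, with kernel filtered by modules $\Delta(\delta')$ with $\delta'>\delta$. These have $\delta'_1=s$, so we finish by descending induction.
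\end{proof}

\subsection{Graded modules}\label{sect:graded}

Until the end of Section~\ref{sect:windows} we work over a regular noetherian ring $k$, and $L\subset U^\vee$ is a direct summand of rank $c$. Form the Koszul dg algebras
\[ E=A\otimes\wedge^\bullet L,\qquad F=B\otimes\wedge^\bullet L^\perp. \]
The exterior generators have cohomological degree $-1$ and internal degree 2, and their differentials are their images in $A$ and $B$. In the extreme cases we write $A^\flat=A\otimes\wedge^\bullet U^\vee$ and $B^\flat=B\otimes\wedge^\bullet U$. From now on `degree' alone means internal degree, and the twist $(-d)$ raises it by $d$. We use right $E$-modules and left $F$-modules, and give the definitions for $E$.

Let $\cD(E)$ be the derived category of graded dg modules $M$ such that each $M_d$ is perfect over $k$, and is acyclic for $d\ll0$. By Lemma~\ref{lem:degzero}(1), each $M_d$ is then perfect over $E_0=A_0$. We need three kinds of subcategory:
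\begin{itemize}
\item $\cD_{\ge d}$, the modules living in degrees at least $d$;
\item $\cS_d$, the modules living in degree $d$ only;
\item $\cP_d$, the modules $N\Lo_{A_0}E(-d)$ for $N\in\Perf(A_0)$.
\end{itemize}
Both $\cS_d$ and $\cP_d$ are equivalent to $\Perf(A_0)$, via $M\mapsto M_d$. We have
\begin{equation}\label{eq:orth}
\RHom(P,M)=\RHom_{A_0}(P_d,M_d)\ \text{ for }P\in\cP_d,\qquad \RHom(\cD_{\geq d+1},\cS_d)=0.
\end{equation}
For each $d$, a module $M$ sits in two exact triangles
\[ M_{\ge d}\to M\to M_{<d},\qquad M^{<d}\to M\to M^{\ge d}, \]
with $M_{\ge d},M^{\ge d}\in\cD_{\ge d}$. Here $M_{<d}$ is a finite extension of objects of the $\cS_i$ with $i<d$, and $M^{<d}$ is a finite extension of objects of the $\cP_i$ with $i<d$. The first triangle is truncation. The second comes from repeatedly taking the cone on $M_i\Lo_{A_0}E(-i)\to M$, where $i$ is the lowest degree present. The piece in $\cP_i$ is induced from $(M\Lo_EA_0)_i$, which we call the \emph{generators} of $M$ in degree $i$.

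We call $M$ \emph{bounded} if it lives in finitely many degrees, and \emph{perfect} if it has generators in finitely many degrees. We call it \emph{finite} if its total cohomology is finitely generated over $R_1$.

\section{Koszul duality}\label{sect:koszul}

\subsection{A bound on weights}

The Koszul complex $\cO(X_2)\otimes\wedge^\bullet U$ of the map $\mu_2$ is a complex of polynomial representations of $\GL(V)$, and its internal degree is the polynomial degree.

\begin{lem}\label{lem:weights}
Work over an algebraically closed field. Let $N\in\Rep_m(G_2)$, where $m\geq v-1-2q$. Then every $\GL(V)$-weight in the cohomology of
\[ \RG\big(G_2,\ N\otimes\cO(X_2)\otimes\wedge^\bullet U\big) \]
has all its coordinates at most $m$. The same holds for $G_1$, $\cO(X_1)\otimes\wedge^\bullet U^\vee$ and $\GL(V^\vee)$, if $m\ge v-1-2s$.
\end{lem}
\begin{proof}
Write $V=V_1\oplus V'$ with $V_1$ a coordinate line, so that $X_2=Q\times X_2'$ with $X_2'=\Hom(V',Q)$. Fix $d>m$. We must show that the part of $V_1$-weight $d$ is acyclic. Filtering by the degree in $\wedge^\bullet(\wedge^2V')$, we reduce to showing that $\RG(G_2,N\otimes C)=0$, where $C$ is the Koszul complex with terms
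\[ \wedge^jV'\otimes\Sym^{d-j}Q^\vee\otimes\cO(X_2'),\qquad 0\le j\le v-1. \]

Consider the subbundle
\[ Z=\{(\ell,y'):y'(V')\subset\ell^\perp\}\subset\P Q\times X'_2. \]
The sheaf $\cO_Z(d)$ has a Koszul resolution by the bundles $\wedge^jV'\otimes\cO(d-j)$. These have no higher cohomology, because $d-j>-2q$. Hence $C\simeq\RG(Z,\cO(d))$. If $P\subset G_2$ is the stabilizer of a line $\ell$, it follows that
\[ \RG(G_2,N\otimes C)=\RG\big(P,\ N\otimes\ell^{-d}\otimes\cO(\Hom(V',\ell^\perp))\big). \]

Take a cocharacter of $P$ with weights $1,0,-1$ on $\ell$, $\ell^\perp/\ell$ and $Q/\ell^\perp$. Its weights on the last representation are at most $m-d<0$. Its weights on the functions on the unipotent radical of $P$ are at most zero. So by the Hochschild complex, the cohomology of the unipotent radical has strictly negative weights. The cocharacter is central in a Levi subgroup, so the cohomology of $P$ vanishes.
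\end{proof}

\begin{cor}\label{cor:bounds}
The cohomology of $A^\flat$ lies in degrees at most $2qv$, and that of $eA^\flat$ in degrees at most $(2q-\epsilon)v$. For $B^\flat$ and $B^\flat f$ the bounds are $2sv$ and $(2s-\epsilon)v$. In particular $A$ and $B$ are finite over $R_1$ and $R_2$.
\end{cor}
\begin{proof}
We check this on fibres. We have $v-1-2s=2q-\epsilon$, and the $G_1$-modules $\End\Sigma$ and $\Hom(\Sigma,e\Sigma)$ have widths at most $2q$ and $2q-1$. Apply the lemma with $m=2q$ and $m=2q-\epsilon$, noting that the terms of the Koszul complex are good. The argument for $B$ is the same.
\end{proof}

\subsection{The kernel}

On the free module $\Sigma^\vee\otimes\wedge^\bullet U\otimes\cO(X_1\times X_2)$ consider the operator
\[ \partial=\mathrm{cl}(yx)^\top+\iota_{\mu_2(y)}-\mu_1(x)\wedge. \]
By \eqref{eq:W} we have $\partial^2=0$. Let $\Sigma_{(i)}$ be a copy of $\Sigma$ on which only $G_i$ acts. Tensoring over $\cO(X_1)$ with $\cO(X_1)^\vee$, and adding two inert factors, we get a complex of $G_1\times G_2$-modules
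\[ \cN=\Sigma_{(1)}\otimes\Sigma_{(2)}^\vee\otimes\Sigma^\vee\otimes\cO(X_1)^\vee\otimes\wedge^\bullet U\otimes\cO(X_2). \]
We put $\cO(X_1)_a^\vee\otimes\wedge^jU\otimes\cO(X_2)_b$ in internal degree $a+2j+b$ and cohomological degree $-a-j$. Now take coinvariants for $G_1$ (the dual of the invariants in the dual), followed by invariants for $G_2$. The result is our kernel
\[ \cK=\Hom_{G_2}\big(\Sigma,\ A^\vee\otimes\cO(X_2)\big)\otimes\wedge^\bullet U. \]
By Lemma~\ref{lem:good} it commutes with base change. Its degree zero part is $\Theta^\vee$.

The algebra $A$ acts on $\cK$ on the left through $\Sigma_{(1)}$, and $B$ acts on the right through $\Sigma_{(2)}$. We let $\xi\in L$ act by $-\iota_\xi$ and $u\in L^\perp$ by $u\wedge$. These operators anticommute, because $\langle\xi,u\rangle=0$, and
\[ [\partial,-\iota_\xi]=\langle\xi,\mu_1\rangle,\qquad[\partial,u\wedge]=\langle u,\mu_2\rangle. \]
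So $\cK$ is a dg $(E,F)$-bimodule, except that $E_d$ lowers the internal degree by $d$ and acts with its cohomological degree increased by $d$.\footnote{For signs, give $\Sigma$ and $\Sigma_{(1)}$ their half-spin parities, regard $\Sigma_{(2)}$ as even, and use the Koszul rule. On $G_1$-coinvariants the total parity agrees with the cohomological degree.} Dualizing and shifting corrects both of these, so we get a functor
\[ \Phi\colon\cD(F)^\op\to\cD(E),\qquad\Phi(M)_d=(\cK\Lo_FM)_d^\vee\,[d]. \]

\begin{lem}\label{lem:simple}
$\Phi(B_0)\simeq\Theta\Lo_{A_0}E$.
\end{lem}
\begin{proof}
For $N=A_a^\vee$, the natural map
\[ \Hom_{G_2}(\Sigma,N)\Lo_{B_0}B\to\Hom_{G_2}(\Sigma,N\otimes\cO(X_2)) \]
is a quasi-isomorphism. Indeed, on fibres Lemma~\ref{lem:good} and (G4) reduce this to the tautological case $N=\Sigma$. Now filter $\cK$ by the $F$-submodules generated in degrees at most $d$. Since $U/L^\perp=L^\vee$, the graded pieces are $\Hom_{G_2}(\Sigma,E_d^\vee)\Lo_{B_0}F$, up to shift. It follows that $\cK\Lo_FB_0=\cK\otimes_FB_0$, and that
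\[ \Phi(B_0)=\Hom_{G_2}(\Sigma,E^\vee)^\vee. \]
The degree zero part of this module is $\Theta$, so it receives a map from $\Theta\Lo_{A_0}E$. To see that this map is a quasi-isomorphism we may replace $E$ by $A_a$ and pass to a fibre. There it is dual to $\Hom_{G_2}(\Sigma,A_a^\vee)\to\RHom_{G_2}(\Sigma,A_a^\vee)$, and we apply Lemma~\ref{lem:good} again.
\end{proof}

\subsection{Exactness of the kernel}

The next result is the heart of the paper. The idea is to single out one direction in $V$. In that direction, local cohomology cuts $\cN$ into two halves, and Lemma~\ref{lem:weights} shows that each half is killed by one of the two groups.

\begin{prop}\label{prop:exact}
The complex $\cK$ is acyclic in positive degrees. Thus $\Phi(F)\simeq\Theta$, placed in degree zero.
\end{prop}
\begin{proof}
We may work over an algebraically closed field. On complexes with bounded finite-dimensional cohomology, write
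\[ I(N)=\RG(G_2,N),\qquad J(N)=\RG(G_1,N^\vee)^\vee. \]
By (G1), (G2) and Lemma~\ref{lem:good}, in each degree we have $\cK\simeq IJ(\cN)$. The $\GL(V)$-weights of $\cN$ have non-negative coordinates, whose sum is the degree. So we may write $V=V_1\oplus V'$ as before, fix a weight for $V'$ and a weight $t>0$ for $V_1$, and show that $IJ$ kills the corresponding weight space $\cN_t$.

\emph{Step 1: a complex on $S\times Q$.} Write $X_1=S\times X_1'$ and $X_2=Q\times X_2'$, with coordinates $(x_1,x')$ and $(y_1,y')$. Define $\cM$ in the same way as $\cN$, keeping the $V'$-weight fixed, but with the factor $\cO(S)^\vee$ replaced by $\cO(S)$. Then
\[ \cM=\cM_0\otimes\cO(S)\otimes\cO(Q), \]
where $\cM_0$ is finite-dimensional and has $V_1$-weights in $[0,v-1]$. This is an equivariant dg-sheaf on $S\times Q$, in which $x_1$ has cohomological degree (R-charge) 1.

We claim that $\cM$ is acyclic where $x_1$ and $y_1$ are both non-zero. Every term of $\partial$ other than $\mathrm{cl}(y_1x_1)^\top$ involves $x'$ or $y'$. So $\cM$ has a finite filtration whose pieces are sums of copies of $\Sigma^\vee\otimes\cO$, with differential $\mathrm{cl}(y_1x_1)^\top$. Where $z=y_1x_1\neq0$ we can locally choose $z'$ with $\mathrm{cl}(z)\mathrm{cl}(z')+\mathrm{cl}(z')\mathrm{cl}(z)=1$, and this gives a contracting homotopy.

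\emph{Step 2: cutting $\cN_t$ in half.} By Step 1 there is a Mayer--Vietoris triangle
\[ \RG_{\{x_1=y_1=0\}}\cM\ \to\ \RG_{\{x_1=0\}}\cM\oplus\RG_{\{y_1=0\}}\cM\ \to\ \cM. \]
Up to a shift, local cohomology along $x_1=0$ replaces $\cO(S)$ by $\cO(S)^\vee\otimes V_1^{2s}$. Likewise, local cohomology along $y_1=0$ replaces $\cO(Q)$ by $\cO(Q)^\vee\otimes V_1^{-2q}$. Both $\cO(S)$ and $\cO(Q)^\vee$ have non-positive $V_1$-weights, so the weights of $\RG_{\{y_1=0\}}\cM$ are at most $v-1-2q\le2s$. Taking the part of weight $t+2s$, we get a triangle of complexes of $G_1\times G_2$-modules
\[ \cN_-\to\cN_t\to\cN_+. \]
Here, up to shifts,
\[ \cN_+=\big(\cM_0\otimes\cO(S)\otimes\cO(Q)\big)_{t+2s},\qquad \cN_-=\big(\cM_0\otimes\cO(S)^\vee\otimes\cO(Q)^\vee\big)_{t+2q}. \]
The cohomological degree bounds the degree in $x_1$, and the weight then bounds the degree in $y_1$. So these complexes have finite-dimensional terms. Moreover $\cN_+$ is bounded below, $\cN_-$ is bounded above, and $\cN_t$ is bounded. Therefore all three have bounded cohomology.

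\emph{Step 3: $I(\cN_+)=0$ and $J(\cN_-)=0$.} Filter $\cN_+$ by the degree in $x$, so that only the term $\iota_{\mu_2}$ of the differential survives on the graded pieces. As complexes of $G_2$-modules, these pieces are sums of weight spaces of
\[ \Sigma_{(2)}^\vee\otimes\Sigma^\vee\otimes\cO(X_2)\otimes\wedge^\bullet U, \]
and their $V_1$-weights are at least $t+2s$. By Lemma~\ref{lem:weights} with $m=2s$ they are killed by $I$. The cohomological degrees of the steps of the filtration tend to $+\infty$, so $I(\cN_+)=0$.

Symmetrically, filter $\cN_-^\vee$ by the degree in $y$. The pieces are sums of weight spaces of $\Sigma_{(1)}^\vee\otimes\Sigma\otimes\cO(X_1)\otimes\wedge^\bullet U^\vee$, and their $V_1^\vee$-weights are at least $t+2q$. Lemma~\ref{lem:weights} with $m=2q$ gives $J(\cN_-)=0$.

\emph{Step 4: conclusion.} It remains to see that $I(N)=0$ implies $IJ(N)=0$. The bounded derived category of finite-dimensional $G_1\times G_2$-modules is generated by the objects $N'\boxtimes\nabla(\delta)$. The exact functor taking $N$ to the cone on $I(N)\to N$ kills those with $\delta=0$ and fixes the others. So if $I(N)=0$, then $N$ lies in the subcategory generated by those with $\delta\ne0$, and $IJ$ kills these. Hence $IJ$ kills both $\cN_+$ and $\cN_-$, and so it kills $\cN_t$.
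\end{proof}

\subsection{The equivalence}

\begin{thm}\label{thm:koszul}
The functor $\Phi\colon\cD(F)^\op\to\cD(E)$ is an equivalence. It identifies the subcategories $\cD_{\ge d}$ on the two sides, and takes $\cP_d$ onto $\cS_d$ and $\cS_d$ onto $\cP_d$. A module $M$ is finite if and only if $\Phi(M)$ is finite. Moreover every finite $A$-module or $B$-module is perfect.
\end{thm}
\begin{proof}
If $M\in\cD_{\ge d}$ then $\Phi(M)\in\cD_{\ge d}$, and $\Phi(M)_d=\phi(M_d)[d]$. By Proposition~\ref{prop:exact} and Lemma~\ref{lem:simple}, $\Phi$ maps $\cP_d$ to $\cS_d$ and $\cS_d$ to $\cP_d$. Both of these functors are equivalences, since $\phi$ is one. Consider the map
\[ \RHom(M,M')\to\RHom(\Phi M',\Phi M). \]
By \eqref{eq:orth} it is an isomorphism when $M\in\cP_i$ and $M'\in\cS_j$: both sides vanish if $i\neq j$, and if $i=j$ it is the map induced by $\phi$. Both sides also vanish when $M\in\cP_i$ and $M'\in\cD_{\ge i+1}$. So it is an isomorphism for perfect $M$ and arbitrary $M'$. A general $M$ is the homotopy colimit of the perfect modules $M^{<d}$. Then $\Phi M$ is the homotopy limit of the $\Phi(M^{<d})$, because $\Phi(M^{\ge d})\in\cD_{\ge d}$. Hence $\Phi$ is fully faithful.

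Its image contains all bounded modules. For any $M''\in\cD(E)$, the tower $M''_{<d}$ therefore lifts to a sequence of perfect $F$-modules whose successive cones lie in the $\cP_d$. The homotopy colimit of this sequence is sent to $M''$. So $\Phi$ is an equivalence, and it exchanges bounded modules with perfect ones.

Write $\Phi_0$ for the functor in the case $L=0$, where $E=A$ and $F=B^\flat$. By Corollary~\ref{cor:bounds} the module $B^\flat$ is bounded, so $\Theta=\Phi_0(B^\flat)$ is a perfect $A$-module. By Lemma~\ref{lem:degzero}(2) so is $A_0$, and using $\tau$ it is also perfect as a left module. For any finite $A$-module $M$, the cohomology of $M\Lo_AA_0$ is thus finitely generated over $R_1$. It is also killed by the augmentation ideal, so it is bounded, and $M$ is perfect. Conversely perfect modules are finite, by Corollary~\ref{cor:bounds}. The same holds for $B$ by symmetry.

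Now let $L$ be arbitrary and $M\in\cD(F)$. By definition, the restriction of $\Phi(M)$ to $A$ is $\Phi_0(B^\flat\Lo_FM)$. So $\Phi(M)$ is finite if and only if $B^\flat\Lo_FM$ is bounded. But $M$ is a module over $R_2\otimes\wedge^\bullet L^\perp\simeq\Sym(U/L^\perp)$, and $B^\flat\Lo_FM$ is its derived fibre at the origin. This fibre is bounded exactly when $M$ is finite.
\end{proof}

\begin{cor}\label{cor:resolutions}
As $A$-modules in degree zero, $\Theta$ has generators in degrees $[0,2sv]$, and $f\Theta$ has generators in degrees $[0,(2s-\epsilon)v]$.
\end{cor}
\begin{proof}
These modules are $\Phi_0(B^\flat)$ and $\Phi_0(B^\flat f)$. Apply Corollary~\ref{cor:bounds}.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{thm:koszul} uses only the inequality $v\le2s+2q+1$, and this range is sharp. Suppose $v$ is larger, work over a field, and let $L$ be spanned by a form $\omega$ of rank $2q+2$. Then $L$ meets the image of $\mu_2$ only at the origin, so every finite $F$-module is bounded. The theorem would then make every finite $E$-module perfect. But $\dim\ker\omega\ge2s$, so the section of $\Pf_s$ by $\omega$ is singular at a point of rank $2s$. By \S\ref{sect:sheaves}, $\cA$ is a matrix algebra near that point, so we have a contradiction.
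\end{rem}

\section{Windows}\label{sect:windows}

Let $\cC(E)\subset\cD_{\ge0}(E)$ be the category of finite modules in non-negative degrees. Our window is
\[ \cW(E)=\{M\in\cC(E):\ \RHom(\cS_d,M)=0\text{ for all }d\ge0\}. \]
Let $\fm\subset R_1$ be the augmentation ideal.

\begin{lem}\label{lem:saturation}
A module $M\in\cC(E)$ lies in $\cW(E)$ if and only if $\RG_\fm M$ lives in negative degrees. The window $\cW(E)$ maps by an equivalence to the quotient of $\cC(E)$ by its bounded objects.
\end{lem}
\begin{proof}
The module $M'=(\RG_\fm M)_{\ge0}$ is a bounded object of $\cC(E)$. For any bounded $N\in\cC(E)$ we have $\RHom(N,M)=\RHom(N,\RG_\fm M)=\RHom(N,M')$. So $M\mapsto M'$ is right adjoint to the inclusion of the bounded objects, and both claims follow.
\end{proof}

In particular, whether $M$ lies in the window depends only on the underlying $A$-module.

For $d\ge0$, let $\cQ_d(E)\subset\cP_d(E)$ be the thick subcategory generated by
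\[ \begin{cases} E(-d)&\text{if }d+2c<2sv-\epsilon v,\\ eE(-d)&\text{if }2sv-\epsilon v\le d+2c<2sv,\\ 0&\text{if }2sv\le d+2c.\end{cases} \]
The algebra $E$ is isomorphic to $\Hom_A(E,A)$, up to a twist and a shift. Explicitly, for $N\in\Perf(A_0)$ we have
\begin{equation}\label{eq:frobenius}
\RHom_E\big(M,N\Lo_{A_0}E(-d)\big)=\RHom_A\big(M,N\Lo_{A_0}A(-d-2c)\big)\otimes\det L\,[c].
\end{equation}
Finite modules are perfect over $A$. So by \eqref{eq:orth} and \eqref{eq:frobenius}, morphisms in either direction between $\cP_d$ and $\cC(E)$ form perfect complexes over $k$. Together with Lemma~\ref{lem:degzero}(1), this shows that each $\cQ_d(E)$ is admissible in $\cC(E)$. Also $\RHom(\cQ_i,\cQ_j)=0$ for $i<j$.

\subsection{Without the linear section}

Here we take $L=0$, so that $E=A$.

\begin{prop}\label{prop:window}
$\cW(A)=\langle\cQ_{2sv-1}(A),\ldots,\cQ_1(A),\cQ_0(A)\rangle$.
\end{prop}
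\begin{proof}
As an $R_1$-module, $A$ is perfect, with generators $A^\flat$. The local cohomology of $R_1$ lives in degrees at most
\[ -v(v-1)=-2sv-(2q-\epsilon)v. \]
By Corollary~\ref{cor:bounds}, $\RG_\fm A$ lives in degrees at most $-2sv+\epsilon v$, and $\RG_\fm(eA)$ lives in degrees at most $-2sv$. By Lemma~\ref{lem:saturation}, every $\cQ_d(A)$ lies in $\cW(A)$.

Let $\cT\subset\cC(A)$ be the thick subcategory generated by the $\cQ_d(A)$ and the bounded objects. By Lemma~\ref{lem:saturation} it remains to show that $\cT=\cC(A)$. Since finite modules are perfect, it is enough to show that $\cP_d\subset\cT$ for all $d\ge0$. We use induction on $d$. There is nothing to prove if $d<2sv-\epsilon v$.

Let $\mathbb D$ be the duality on perfect right $A$-modules given by $\RHom_A(-,A)$ and $\tau$. It takes $\cP_i$ to $\cP_{-i}$ and fixes $eA$. It also preserves bounded modules, since these are the finite modules supported at $\fm$. Put $N=\Theta$ if $d\ge2sv$, and $N=f\Theta$ if $2sv-\epsilon v\le d<2sv$. By Corollary~\ref{cor:resolutions}, the bounded module $\mathbb D(N)(-d)$ has generators in degrees $[0,d]$, so it lies in $\cT$. By induction, so does its piece in $\cP_d$, which is
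\[ \mathbb D(N\Lo_{A_0}A)(-d). \]
By Lemma~\ref{lem:degzero}(2) and (3), this object and $\cQ_d(A)$ together generate $\cP_d$.
\end{proof}

\subsection{With the linear section}

For general $L$, define
\[ \cH(E)=\{M\in\cC(E):\ \RHom(\cS_d,M)=0=\RHom(M,\cP_d)\text{ for all }d\ge0\}. \]

\begin{prop}\label{prop:windowL}
$\cW(E)=\langle\cQ_{2sv-2c-1}(E),\ldots,\cQ_0(E),\cH(E)\rangle$.
\end{prop}
\begin{proof}
As an $A$-module, an object of $\cQ_d(E)$ is an extension of objects of $\cQ_{d+2j}(A)$ for $0\le j\le c$. So it lies in the window. By admissibility, we need only identify $\cH(E)$ with the left orthogonal of the $\cQ_d(E)$ inside $\cW(E)$. One inclusion is clear.

Suppose $M\in\cW(E)$ is left orthogonal to all the $\cQ_d(E)$. By \eqref{eq:frobenius}, the $A$-module $M$ is left orthogonal to $\cQ_d(A)$ for all $d\ge2c$. It lies in $\cW(A)$, so Proposition~\ref{prop:window} shows that it lies in $\langle\cQ_{2c-1}(A),\ldots,\cQ_0(A)\rangle$. It is therefore left orthogonal to the whole of $\cP_d(A)$ for every $d\ge2c$. Using \eqref{eq:frobenius} again, we get $M\in\cH(E)$.
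\end{proof}

By symmetry the same result holds for left $F$-modules, with $(q,c',f)$ in place of $(s,c,e)$. The contravariant equivalence $\Phi$ exchanges the two conditions which define $\cH$, so Theorem~\ref{thm:koszul} gives the following.

\begin{cor}\label{cor:H}
$\Phi$ restricts to an equivalence $\cH(F)^\op\simeq\cH(E)$.
\end{cor}

\section{The Pfaffian varieties}\label{sect:pfaffian}

\subsection{From modules to sheaves}\label{sect:sheaves}

Since $R_1$ is generated in degree 2, graded modules describe two copies of the category that we want. We separate these as follows.

Let $p_0,p_1$ be the projections of $\Sigma$ onto $\Sigma^0,\Sigma^1$. They lie in both $A_0$ and $B_0$. The half-spin modules are the two eigenspaces of the scheme-theoretic centre of $G_1$, and also of the centre of $G_2$. So $A_d$ and $B_d$ shift parity by $d$. Call a right module \emph{even} if $M_d=M_dp_d$ for all $d$, and \emph{odd} if $M_d=M_dp_{d+1}$, reading the index of $p$ modulo 2. We use the same words for left modules. Every module is canonically the sum of an even module and an odd one, and all the subcategories defined above split accordingly. We have $p_i\Theta=\Theta p_i$, so by Lemma~\ref{lem:simple} the functor $\Phi$ respects this splitting.

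Let $P=p_0A\oplus p_1A(-1)$ be the even part of $A\oplus A(-1)$, and put
\[ \tilde A=\bigoplus_{m\ge0}\Hom(P,P(2m)). \]
This is the algebra $A$ with a new grading, in which $R_1$ is generated in degree 1. Even graded $A$-modules are the same as graded $\tilde A$-modules, via $\tilde M_m=M_{2m}\oplus M_{2m+1}$. We define $\cA$ to be the sheaf on $\P U$ associated to $\tilde A$. It is coherent by Corollary~\ref{cor:bounds}, and flat over $\Z$. It is a sheaf of algebras on $\Pf_s$, since the Pfaffians of size $2s+2$ vanish on the image of $\mu_1$. We define $\cB$ in the same way from left $B$-modules, so that the left module $\cB$ corresponds to $Bp_0\oplus Bp_1(-1)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Every coherent $\cA$-module comes from a finite $A$-module, and these are perfect by Theorem~\ref{thm:koszul}. The injective maps in $X_1$ form a torsor, for the group of symplectic similitudes of $S$, over the locus of rank exactly $2s$ in $\Pf_s$. Extend $\Sigma$ to a representation of that group by letting scalars act on $\Sigma^i$ with weight $i$. Then $\Sigma$ descends to a vector bundle on this locus, whose endomorphism algebra is $\cA$. The same argument applies to $\cB$.
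\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
First let $T$ be affine. The sheaf of dg algebras associated to $E$ is the Koszul model of $\cA_L$. By Serre's theorem and Lemma~\ref{lem:saturation}, the functor
\[ \Psi_1(\mathcal F)=\bigoplus_{m\ge0}\RG(\mathcal F(m)) \]
is an equivalence from $\D(\cA_L)$ to the even part of $\cW(E)$. Since $\epsilon v$ is even, it identifies $\sA_{c+i}(-i)$ with the even part of $\langle\cQ_{2i+1}(E),\cQ_{2i}(E)\rangle$. The endomorphism algebra of the generator of this subcategory is $\tilde A_0$ or $e\tilde A_0e$, independently of $L$. So Proposition~\ref{prop:windowL} gives the first decomposition, with $\sC$ the even part of $\cH(E)$.

In the same way we get a decomposition of the category of left $\cB_L$-modules. The functor $\mathrm R\mathcal Hom(-,\cB_L)$ is an anti-equivalence between the bounded derived categories of left and right modules. Indeed, by \eqref{eq:frobenius} it agrees on underlying $\cB$-modules with $\mathrm R\mathcal Hom(-,\cB)$, up to a shift and a line bundle, and coherent $\cB$-modules are perfect. Composing with this duality, we get an equivalence $\Psi_2$ from $\D(\cB_L)$ to the even part of $\cW(F)^\op$. The duality reverses both the order of the components and the twists, so we obtain the second decomposition, with $\sC'$ the even part of $\cH(F)^\op$. Now Corollary~\ref{cor:H} gives $\sC'\simeq\sC$. This equivalence is $T$-linear, being built from two functors which each dualize the action of $\Perf(T)$.

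For general regular $T$, the algebras $E$ and $F$ and the bimodule $\cK$ are globally defined sheaves on $T$, since no splitting of $L\subset U^\vee$ enters their definition. All our functors and subcategories are defined at the dg level and are compatible with localization on $T$. The result follows by Zariski descent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Apply part (2) to the universal subbundle on $T_0=\Gr(c,U^\vee)$, which is smooth over $\Z$. Here the maps $\P L^\perp\to\P U$ and $\P L\to\P U^\vee$ are Grassmannian bundles, or have empty source. So locally $\cA_L$ and $\cB_L$ are obtained from $\cA$ and $\cB$ by extending scalars to a polynomial ring, and part (1) shows that $\D=\Perf$ for both.

Any other pair $(T,L)$ is pulled back along a map $T\to T_0$. The operation $-\otimes_{\Perf(T_0)}\Perf(T)$ takes these categories to the categories of perfect modules over the derived pullbacks. It also preserves linear equivalences and semi-orthogonal decompositions \cite[\S\S2--3]{Per}.
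\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Take $s=1$, $q=2$ and $v=7$. Then $c=7=sv$ and $c'=14=qv$, so Theorem~\ref{thm:main}(3) gives $\Perf(\cA_L)\simeq\Perf(\cB_L)$. By part (1), $\cA$ is the endomorphism algebra of a vector bundle on $\Pf_1=\Gr(2,V)$, and so is $\cB$ away from the forms of rank 2. Morita equivalence now proves the second statement of the theorem.

For the first statement we check that the geometric argument of \cite{BC} works over any algebraically closed field. If $Y_1$ is a smooth three-fold, then no plane $\Pi\in Y_1$ lies in the kernel of a non-zero form $\omega\in L$, since such a form would be a tangent hyperplane at $\Pi$. If some $\omega\in L$ had rank 2, then the six-dimensional variety $\Gr(2,\ker\omega)$ would meet the six hyperplanes given by $L/\langle\omega\rangle$, producing such a plane. If $\omega\in L$ has rank 4, the normal space to $\Pf$ at $\omega$ is $\wedge^2(\ker\omega)^\vee$. Should $L$ fail to surject onto it, some non-zero element of $\wedge^2\ker\omega$ would lie in $L^\perp$. This element is decomposable, since $\dim\ker\omega=3$, so again we would get such a plane.

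Thus on every geometric fibre $\P L$ avoids the forms of rank 2 and is transverse to $\Pf$. Both intersections are then smooth over $k$ of relative dimension 3, and agree with the derived intersections.
\end{proof}

\begin{rem}
We finish with some other cases in which no non-commutative algebra appears. Let $s=1$ and $c=v$, and let $L$ be generic over an algebraically closed field of any characteristic. Write $Y_1$ and $Y_2$ for the linear sections of $\Pf_1$ and $\Pf_q$.
\begin{itemize}
\item $v=5$. We get a derived equivalence between two quintic curves of genus one.
\item $v=6$. Here $Y_1$ is a K3 surface of degree 14 and $Y_2$ is a Pfaffian cubic four-fold. Since $f\Sigma$ has rank one, we get
\[ \D(Y_2)=\langle\D(Y_1),\cO,\cO(1),\cO(2)\rangle. \]
This extends Kuznetsov's decomposition \cite{KuzLines} to all characteristics, including 2 and 3.
\item $v=9$. We get a derived equivalence between two Calabi--Yau five-folds.
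\end{itemize}
We have not compared our functors with those of \cite{BC,KuzLines,ADS} over $\mathbb C$, and we make no claim that the resolutions are minimal when $v$ is even.
\end{rem}

\end{document}
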